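\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbM}{\mathbb{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\an}{an}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Maximal self-improvement for nonlocal equations]{Maximal self-improvement for nonlocal equations with measurable conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

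\subjclass[2020]{Primary: 35R09, 35B65; Secondary: 42B37, 47G20}
\keywords{nonlocal equations, measurable coefficients, self-improving properties, Rellich inequality}

\begin{abstract}
We prove that weak solutions of nonlocal equations with kernel $(\sigma(x)+\sigma(y))|x-y|^{-d-2s}$ have $\min\{1,2s\}$ derivatives in $L^q$ for some $q>2$, for every measurable $\sigma$ that lies between two positive constants. This order of differentiability is optimal and does not depend on the ellipticity ratio. The proof rests on a new pointwise inequality for the fractional Laplacian. For coefficients that also depend on the direction of $x-y$, the result holds when $s$ is close to $0$ or $1$, and it fails in general. We obtain in particular a gradient estimate of Meyers type that is uniform as $s\nearrow1$. For $s>\frac12$ we also show that the nonlocal Meyers' example of Balci, Diening, Kassmann and Lee is sharp in its class, up to a constant factor.
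\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Weak solutions of elliptic equations with measurable coefficients are more regular than their definition requires. For equations of second order, this self-improvement concerns integrability only. For nonlocal equations it also concerns differentiability, and a basic problem is to decide how much is gained. The available proofs give a small gain, which deteriorates as the ellipticity ratio grows. In this paper we determine the gain of differentiability exactly for a natural class of kernels. It turns out to be independent of the ellipticity ratio.

Let $s\in(0,1)$, and let $a$ be measurable and symmetric with $0<\lambda\le a\le\Lambda$. By \cite{BR13,KMS15,Sch16,ABES19}, weak solutions of
\begin{equation}\label{eq:intro}
\mathrm{p.v.}\!\int_{\R^d}\frac{u(x)-u(y)}{|x-y|^{d+2s}}\,a(x,y)\,dy=0
\end{equation}
belong to $W^{s+\epsilon,2+\epsilon}_{\rm loc}$ for some $\epsilon>0$. Balci, Diening, Kassmann and Lee \cite{BDKL25} ask for sharp bounds on $\epsilon$ in terms of the assumptions on $a$. They propose two kernels as counterparts of the equation $\dv(\bbA\nabla u)=0$. With $\widehat h=h/|h|$, both have the form
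\begin{equation}\label{eq:ak}
a_k(x,y)=\tfrac12\big(k(x,\widehat{x-y})+k(y,\widehat{x-y})\big),
\end{equation}
where
\begin{equation}\label{eq:models}
k(x,\omega)=\frac{|\bbM(x)^{-1}\omega|^{-d-2s}}{\det\bbM(x)}
\qquad\text{or}\qquad
k(x,\omega)=\langle\bbA(x)\omega,\omega\rangle .
\end{equation}
In the second model they construct a solution $|x|^{-\delta}x_1$ of limited regularity. If the matrices are multiples of the identity, both models reduce to $k(x,\omega)=\sigma(x)$, the counterpart of the conductivity equation $\dv(\sigma\nabla u)=0$. In this case our main result reads as follows.

\medskip

\textbf{Theorem} [see Theorems \ref{thm:main} and \ref{thm:optimal}]. \emph{Let $d\ge1$, $s\in(0,1)$ and $\theta=\min\{1,2s\}$. Let $a(x,y)=\frac12(\sigma(x)+\sigma(y))$ with a measurable function $\sigma:\R^d\to[\lambda,\Lambda]$.
\begin{enumerate}
\item[(a)] Every weak solution of \eqref{eq:intro} in an open set $\Omega$ belongs to $H^{\theta,q}_{\rm loc}(\Omega)$ with $q=2+c(d)\lambda/\Lambda$. In particular,
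\[
\nabla u\in L^q_{\rm loc}(\Omega)\ \text{ if } s\ge\tfrac12,
\qquad
(-\Delta)^su\in L^q_{\rm loc}(\Omega)\ \text{ if } s\le\tfrac12 .
\]
\item[(b)] The order $\theta$ is optimal. There are continuous functions $\sigma$, arbitrarily close to $1$, with a solution that belongs to no space $H^{t,p}_{\rm loc}$ with $t>\theta$ and $p>1$.
\end{enumerate}}

\medskip

Thus the gain of differentiability is exactly $\min\{s,1-s\}$. We comment on the scope of the theorem and on our further results.

\begin{itemize}
\item[(i)] Theorem \ref{thm:main} covers all measurable $k(x,\omega)$ that are even in $\omega$, with values in $[\lambda,\Lambda]$. Let $\an(k)$ be the largest oscillation of $k(x,\cdot)$ on the sphere. Statement (a) holds whenever
\begin{equation}\label{eq:aniso-intro}
\min\{s,1-s\}\,\an(k)\le c_0\lambda,
\end{equation}
with an absolute constant $c_0$. The oscillation in $x$ is not restricted. Some bound on the anisotropy is necessary: for every $s>\frac12$ and $d\ge2$, Theorem~\ref{thm:aniso} provides a uniformly elliptic $k$ and a solution with $\nabla u\notin L^2_{\rm loc}$. For general $a(x,y)$, see Remark \ref{rem:twopoint}.

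\item[(ii)] Condition \eqref{eq:aniso-intro} is automatic when $s$ is close to $1$. Hence both models in \eqref{eq:models}, with arbitrary uniformly elliptic measurable matrices, satisfy an $L^q$ estimate for $\nabla u$ whose exponent $q>2$ and whose constant are uniform as $s\nearrow1$. Meyers' gradient estimate is therefore already true before the limit is taken.

\item[(iii)] For the second model and $s>\frac12$, Theorem \ref{thm:bmo} shows that $[\log\bbA]_{\rm BMO}\le c(d,s)/q$ implies $\nabla u\in L^q_{\rm loc}$. Consequently, $[\log\bbA]_{\rm BMO}\le c(d,s)(1-t+\frac dq)$ implies $u\in W^{t,q}_{\rm loc}$. The example of \cite{BDKL25} shows that this fails with a larger constant. So that example identifies the correct threshold.

\item[(iv)] If $s\le\frac12$ and \eqref{eq:aniso-intro} holds, then the parabolic problem has maximal $L^2$-regularity for coefficients that are only measurable in space and in time, see Theorem \ref{thm:parabolic}.
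\end{itemize}

We do not decide whether \eqref{eq:aniso-intro} can be dropped for the two special families \eqref{eq:models}, or for $s\le\frac12$. We also do not claim that $q$ in (a) is optimal.

\subsection{Earlier results for nonlocal equations}
Higher integrability for measurable coefficients goes back to Bass and Ren \cite{BR13}, and higher differentiability to Kuusi, Mingione and Sire \cite{KMS15}. Other proofs use commutators \cite{Sch16} or interpolation \cite{ABES19}. Recent extensions treat bounded domains \cite{MS26} and subquadratic growth \cite{LS26}. In all these works the gain is small.

Larger gains have been obtained from regularity of the coefficient. Differentiability of every order $t<\min\{1,2s\}$ is proved in \cite{MSY21} for H\"older continuous coefficients and in \cite{Now23} for VMO coefficients; see also \cite{LWZ26}. Estimates at or above the gradient level are proved in \cite{FMSY22,KNS22} under continuity assumptions. Our theorem reaches the endpoint $t=\min\{1,2s\}$ with no continuity and no smallness. It uses the structure \eqref{eq:ak} instead.

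\subsection{Related results for local equations}
Meyers \cite{Mey63} proved that solutions of $\dv(\bbA\nabla u)=0$ satisfy $\nabla u\in L^q_{\rm loc}$ for some $q>2$. The linear relation between $1/q$ and $[\log\bbA]_{\rm BMO}$ was established in \cite{BDGN22}, and Section \ref{sec:bmo} follows the use of the sharp maximal function in that paper.

The closest analogue of our main theorem comes from boundary value problems. If a symmetric matrix does not depend on the variable transversal to the boundary, then a Rellich identity gives $L^2$ bounds for the full gradient on the boundary, whatever the ellipticity ratio. This is due to Jerison and Kenig \cite{JK81}. In \eqref{eq:ak} the length $|x-y|$ plays the role of the transversal variable. We borrow the name from this analogy, although the mechanism is different.

\subsection{Strategy of the proof}
There are three main steps.

\medskip

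\textit{A pointwise inequality.} For a conductivity $\sigma$, the bilinear form of the equation is $\int\sigma\,\cQ_s(u,v)\,dx$, where $\cQ_s$ is the energy density, or carr\'e du champ, of $(-\Delta)^s$. We test with $v=(-\Delta)^\beta u$. Such test functions are used in \cite{Sch16} for small $\beta$, where the resulting commutator is an error term. We prove that
\begin{equation}\label{eq:rellich-intro}
\cQ_s\big(u,(-\Delta)^\beta u\big)(x)\ge0\qquad\text{for all } x\in\R^d \text{ and } 0<\beta\le\min\{s,1-s\}.
\end{equation}
So $\sigma$ can be replaced by its lower bound, and no error term appears. The inequality of C\'ordoba and C\'ordoba \cite{CC03} comes from the sign of an integrand, but the integrand in \eqref{eq:rellich-intro} has no sign. We deduce \eqref{eq:rellich-intro} from the positive definiteness of a kernel in frequency space. Note that the related curvature-dimension inequality fails for $(-\Delta)^s$ with any finite dimension parameter \cite{SWZ20}.

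\medskip

\textit{Dependence on the direction.} The energy is an average of one-dimensional energies, and we apply \eqref{eq:rellich-intro} on each line. On average, the fractional derivative of order $2\beta$ along a line differs from a multiple of $(-\Delta)^\beta$ by $O(\beta)$. This leads to \eqref{eq:aniso-intro}.

\medskip

\textit{Boundedness at the endpoint.} For $\beta=\min\{s,1-s\}$, the double integral that defines the form need not converge absolutely on $H^{s+\beta}\times H^{s-\beta}$. For kernels \eqref{eq:ak} the form is nevertheless bounded, by a fractional Leibniz rule.

\subsection{Outline}
Section \ref{sec:setting} fixes the setting. Section \ref{sec:rellich} contains the pointwise inequality, and Section \ref{sec:main} the regularity theorem. In Section \ref{sec:bmo} we prove the sharp integrability result, and in Section \ref{sec:examples} we construct the counterexamples. The Leibniz rule is proved in Appendix \ref{app}.

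\section{Nonlocal equations with averaged coefficients}\label{sec:setting}

\subsection{Notation and function spaces}
Functions are real-valued unless complex exponentials appear, in which case forms are extended bilinearly. Balls $B_r$ are centered at the origin, and $\|\cdot\|_p$ is the norm of $L^p(\R^d)$. We write $\cS$ for the Schwartz space and $\cF u(\xi)=\int u(x)e^{-ix\cdot\xi}dx$. The Hardy--Littlewood maximal operator is $M$, and $M_rg=(M|g|^r)^{1/r}$. The mean over the unit sphere is $\fint\dots d\omega$.

The operators $|D|^t$, $|D_\omega|^t$ and $J^t$ have the symbols $|\xi|^t$, $|\xi\cdot\omega|^t$ and $(1+|\xi|^2)^{t/2}$. We set $H^{t,p}=J^{-t}L^p$, $H^t=H^{t,2}$ and $H^\infty=\bigcap_tH^t$. Recall that $H^t=W^{t,2}$ and $H^{1,p}=W^{1,p}$. The multiplier theorems of Marcinkiewicz and Mikhlin give
\begin{equation}\label{eq:mult}
\||D_\omega|^tu\|_p\le C\||D|^tu\|_p,\qquad \||D|^tu\|_p\le C\|u\|_{H^{t,p}}
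\end{equation}
for $t\in[0,1]$ and $p\in(1,\infty)$, with $C=C(d,p)$. Constants that depend on $p$ will be bounded on compact subsets of $(1,\infty)$.

\subsection{Coefficients and weak solutions}
A \emph{coefficient} is a bounded measurable function $k$ on $\R^d\times S^{d-1}$ with $k(x,-\omega)=k(x,\omega)$. It is \emph{elliptic} if $0<\lambda\le k\le\Lambda$. With essential suprema and infima, we put
\[
k^*(x)=\sup_\omega|k(x,\omega)|,\qquad \an(k)=\sup_x\Big(\sup_\omega k(x,\omega)-\inf_\omega k(x,\omega)\Big).
\]
Let $\delta_hu(x)=u(x+h)-u(x)$. With $a_k$ from \eqref{eq:ak}, define
\begin{align*}
\langle\cL_ku,v\rangle=\cE_k(u,v)&=\frac{c_{d,s}}2\iint\frac{(u(x)-u(y))(v(x)-v(y))}{|x-y|^{d+2s}}\,a_k(x,y)\,dy\,dx\\
&=\frac{c_{d,s}}2\iint k(x,\widehat h)\,\frac{\delta_hu(x)\,\delta_hv(x)}{|h|^{d+2s}}\,dh\,dx .
\end{align*}
The constant is chosen so that $\cL_1=(-\Delta)^s$. It satisfies $c_{d,s}\le C(d)s(1-s)$. A \emph{weak solution} of $\cL_ku=f$ in $\Omega$ is a function $u\in W^{s,2}_{\rm loc}(\Omega)$ with
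\[
\Tail(u)=(1-s)\int_{\R^d}\frac{|u(y)|}{(1+|y|)^{d+2s}}\,dy<\infty
\]
and $\cE_k(u,\varphi)=\int f\varphi$ for all $\varphi\in C_c^\infty(\Omega)$.

\subsection{Energy densities}
We define
\[
\cQ_s(u,v)=\frac{c_{d,s}}2\int_{\R^d}\frac{\delta_hu\,\delta_hv}{|h|^{d+2s}}\,dh,
\qquad
\cQ_{s,\omega}(u,v)=\frac{c_{1,s}}2\int_{\R}\frac{\delta_{r\omega}u\,\delta_{r\omega}v}{|r|^{1+2s}}\,dr .
\]
Expanding the product gives, for $u,v\in H^\infty$,
\begin{equation}\label{eq:three}
2\cQ_s(u,v)=u(-\Delta)^sv+v(-\Delta)^su-(-\Delta)^s(uv).
\end{equation}
On each line with direction $\omega$, the operators $\cQ_{s,\omega}$ and $|D_\omega|^t$ act as the one-dimensional $\cQ_s$ and $|D|^t$. Polar coordinates give
\begin{equation}\label{eq:polar}
\cE_k(u,v)=\frac1{m(s)}\int_{\R^d}\fint k(x,\omega)\,\cQ_{s,\omega}(u,v)(x)\,d\omega\,dx,
\end{equation}
where
\[
m(t)=\fint|\omega_1|^{2t}\,d\omega=\frac{\Gamma(t+\frac12)\Gamma(\frac d2)}{\Gamma(\frac12)\Gamma(t+\frac d2)} .
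\]
The constant in \eqref{eq:polar} is identified by taking $k=1$. Note that $m(s)\ge m(1)=1/d$.

The next lemma is a variant of the estimates of Kenig, Ponce and Vega \cite{KPV93} and Li \cite{Li19}. We need the endpoint cases and constants that are independent of $s$, so Appendix \ref{app} contains a proof.

\begin{lemma}[Fractional Leibniz rule]\label{lem:leibniz}
Let $t_1,t_2\in[0,1]$ with $t_1+t_2=2s$, and let $p_1,p_2\in(1,\infty)$. Let $u,v\in H^\infty$ and $\eta\in C_c^\infty(\R^d)$. Then
\begin{align}
\|\cQ_{s,\omega}(u,v)\|_r&\le C(p_1,p_2)\,\||D_\omega|^{t_1}u\|_{p_1}\||D_\omega|^{t_2}v\|_{p_2}
\quad\text{if } \tfrac1r=\tfrac1{p_1}+\tfrac1{p_2}\le1,\label{eq:leibniz}\\
\|\cQ_{s,\omega}(\eta,v)\|_{p_2}&\le C(p_2,\eta)\,\||D_\omega|^{t_2}v\|_{p_2}.\label{eq:leibniz-eta}
\end{align}
\end{lemma}

By \eqref{eq:mult}, \eqref{eq:polar} and \eqref{eq:leibniz}, every coefficient satisfies
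\begin{equation}\label{eq:bounded}
|\cE_k(u,v)|\le C(d,p_1,p_2)\,\|k^*\|_{r'}\,\||D|^{t_1}u\|_{p_1}\||D|^{t_2}v\|_{p_2}.
\end{equation}
In particular, for $0<\beta\le\min\{s,1-s\}$, the operator $\cL_k$ extends from $\cS$ to a map $H^{s+\beta,p}\to H^{\beta-s,p}$ of norm at most $C(d,p)\|k\|_\infty$. By density, the extension agrees with the original operator on $H^s\cap H^{s+\beta,p}$.

\section{A pointwise Rellich inequality}\label{sec:rellich}

Our regularity theory is based on the following result.

\begin{theorem}[Pointwise Rellich inequality]\label{thm:rellich}
Let $d\ge1$, $s\in(0,1)$ and $u\in H^\infty$. If $0<\beta\le\min\{s,1-s\}$, then
\[
\cQ_s\big(u,(-\Delta)^\beta u\big)\ge0\qquad\text{everywhere in }\R^d .
\]
For the largest value of $\beta$ we have, more precisely,
\begin{alignat*}{2}
\cQ_s\big(u,(-\Delta)^{1-s}u\big)&\ge\tfrac s2|\nabla u|^2&\qquad&\text{if } s\ge\tfrac12,\\
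\cQ_s\big(u,(-\Delta)^{s}u\big)&\ge\tfrac14|(-\Delta)^su|^2&&\text{if } s\le\tfrac12 .
\end{alignat*}
\end{theorem}

We call a kernel $K$ \emph{positive definite} if $\sum_{i,j}K(\xi_i,\xi_j)z_i\overline{z_j}\ge0$ for all finite families of points $\xi_i$ and complex numbers $z_i$. Sums, products and pointwise limits of such kernels are positive definite. For $X,Y>0$ and $0<\gamma<1$, let
\begin{equation}\label{eq:G}
G_\gamma(X,Y)=X^\gamma+Y^\gamma-(X+Y)^\gamma=\frac{\gamma}{\Gamma(1-\gamma)}\int_0^\infty(1-e^{-tX})(1-e^{-tY})\frac{dt}{t^{1+\gamma}} .
\end{equation}
This kernel is positive definite. So is $(X+Y)^{-\gamma}$ for every $\gamma\ge0$, because $\Gamma(\gamma)(X+Y)^{-\gamma}=\int_0^\infty e^{-tX}e^{-tY}t^{\gamma-1}dt$ for $\gamma>0$. The kernel $X^\beta+Y^\beta$ is not positive definite, which makes the next lemma the main point.

\begin{lemma}\label{lem:mellin}
If $0<\beta\le\min\{s,1-s\}$, then $(X^\beta+Y^\beta)G_s(X,Y)$ is positive definite. If $s\le\frac12$, then so is $(X^s+Y^s)G_s(X,Y)-X^sY^s$.
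\end{lemma}

\begin{proof}
For $0<\operatorname{Re}z<1$ we have $\int_0^\infty(1-e^{-tX})X^{-z-1}dX=-\Gamma(-z)t^z$. Using this twice in \eqref{eq:G}, we find
\[
\int_0^\infty G_s(X,1)X^{-z-1}\,dX=\frac{s}{\Gamma(1-s)}\,\Gamma(-z)\Gamma(z-s)\qquad(0<\operatorname{Re}z<s).
\]
Assume first that $\beta<s$, and set $\mu=\frac{s-\beta}2$ and $\nu=\frac{s+\beta}2$. Our assumptions mean that $0<\mu<\nu\le\frac12$. Mellin inversion on the line $\operatorname{Re}z=\mu$ and homogeneity give
\[
X^\beta G_s(X,Y)=\frac{s}{2\pi\Gamma(1-s)}\int_\R\Gamma(-\mu-iy)\Gamma(-\nu+iy)\,X^{\nu+iy}Y^{\nu-iy}\,dy .
\]
We exchange $X$ and $Y$, replace $y$ by $-y$, and add the two formulas. This yields
\[
(X^\beta+Y^\beta)G_s(X,Y)=\frac{s}{\pi\Gamma(1-s)}\int_\R|\Gamma(-\nu+iy)|^2\,\operatorname{Re}R(y)\;X^{\nu+iy}\,\overline{Y^{\nu+iy}}\,dy,
\]
where, by Gauss' product formula,
\[
R(y)=\frac{\Gamma(-\mu+iy)}{\Gamma(-\nu+iy)}=\lim_{n\to\infty}n^{\beta}\,\frac{\nu-iy}{\mu-iy}\prod_{j=1}^n\frac{j-\nu+iy}{j-\mu+iy}.
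\]
It suffices to show that $\operatorname{Re}R(y)\ge0$, and by symmetry we may take $y\ge0$. The argument of the $n$-th product is
\[
\arctan\frac y\mu-\arctan\frac y\nu+\arctan\frac y{1-\nu}-\arctan\frac y{1-\mu}+\dots-\arctan\frac y{n-\mu}.
\]
Since $0<\mu<\nu\le1-\nu<1-\mu<2-\nu<\dots$, this is an alternating sum with nonincreasing terms. It therefore lies in $[0,\frac\pi2]$, and $\operatorname{Re}R(y)\ge0$. The case $\beta=s\le\frac12$ follows by letting $\beta\nearrow s$.

For the second claim, write $(X^s+Y^s)G_s(X,Y)=X^sY^sg(\log\frac XY)$. Then $g$ is a continuous positive definite function on $\R$, and $g(t)\to1$ as $|t|\to\infty$. By Bochner's theorem, $g$ is the Fourier transform of a nonnegative measure. Its mass at the origin is $\lim_{T\to\infty}\fint_{-T}^Tg=1$. Hence $g-1$ is positive definite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rellich}]
Fix $x$ and put $w(\xi)=(2\pi)^{-d}e^{ix\cdot\xi}\cF u(\xi)$. Since $u$ is real and $\cQ_s$ is symmetric, \eqref{eq:three} gives
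\begin{equation}\label{eq:freq}
4\cQ_s\big(u,(-\Delta)^\beta u\big)(x)=\iint K(\xi,\zeta)\,w(\xi)\overline{w(\zeta)}\,d\xi\,d\zeta
\end{equation}
with
\[
K(\xi,\zeta)=\big(|\xi|^{2\beta}+|\zeta|^{2\beta}\big)\big(|\xi|^{2s}+|\zeta|^{2s}-|\xi-\zeta|^{2s}\big).
\]
The integral converges absolutely and $K$ is continuous. So it suffices to show that $K$ is positive definite on $\R^d\setminus\{0\}$.

We split the second factor of $K$ in the way known from bifractional Brownian motion \cite{HV03,LN09}. For $|z|\le1$ we have $(1-z)^s=1-\sum_{n\ge1}\gamma_nz^n$, with $\gamma_n>0$ and $\gamma_1=s$. Take $X=|\xi|^2$, $Y=|\zeta|^2$ and $z=2\xi\cdot\zeta/(X+Y)$. Since $X^\beta+Y^\beta=(X+Y)^\beta+G_\beta(X,Y)$, we obtain
\[
K=(X^\beta+Y^\beta)G_s(X,Y)+\sum_{n\ge1}\gamma_n\,\frac{(2\xi\cdot\zeta)^n}{(X+Y)^{n-s-\beta}}\bigg(1+\frac{G_\beta(X,Y)}{(X+Y)^\beta}\bigg).
\]
The first term is positive definite by Lemma \ref{lem:mellin}. Each term of the series is a product of positive definite kernels, because $n-s-\beta\ge0$. Hence $K$ is positive definite.

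If $\beta=1-s$, the term $n=1$ shows that $K-2s\,\xi\cdot\zeta$ is positive definite. If $\beta=s$, Lemma \ref{lem:mellin} shows that $K-|\xi|^{2s}|\zeta|^{2s}$ is positive definite. Together with \eqref{eq:freq}, this gives the two lower bounds.
\end{proof}

We now integrate the inequality against a coefficient. Let $C_0$ be the constant in \eqref{eq:leibniz} for $p_1=p_2=2$. It is an absolute constant.

\begin{proposition}[Coercivity above the energy space]\label{prop:coercive}
Let $k$ be elliptic and $0<\beta\le\min\{s,1-s\}$. Then every $u\in\cS$ satisfies
\[
\cE_k\big(u,(-\Delta)^\beta u\big)\ge\big(\lambda-4C_0\,\beta\an(k)\big)\,\||D|^{s+\beta}u\|_2^2 .
\]
\end{proposition}

\begin{proof}
Put $Z=\||D|^{s+\beta}u\|_2$. Write $k=\sigma+k'$ with $\sigma(x)=\inf_\omega k(x,\omega)$, so that $\sigma\ge\lambda$ and $0\le k'\le\an(k)$. Theorem \ref{thm:rellich} gives
\[
\cE_\sigma\big(u,(-\Delta)^\beta u\big)=\int\sigma\,\cQ_s\big(u,(-\Delta)^\beta u\big)\,dx\ge\lambda\int\cQ_s\big(u,(-\Delta)^\beta u\big)\,dx=\lambda Z^2 .
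\]
To treat $k'$, let
\[
v_\omega=|D|^{2\beta}u-\frac{m(s)}{m(s+\beta)}\,|D_\omega|^{2\beta}u .
\]
Theorem \ref{thm:rellich} in dimension one gives $\cQ_{s,\omega}(u,|D_\omega|^{2\beta}u)\ge0$. Hence $\cQ_{s,\omega}(u,(-\Delta)^\beta u)\ge\cQ_{s,\omega}(u,v_\omega)$. By \eqref{eq:polar} and \eqref{eq:leibniz},
\[
\cE_{k'}\big(u,(-\Delta)^\beta u\big)\ge-\frac{C_0\an(k)}{m(s)}\fint\||D_\omega|^{s+\beta}u\|_2\,\||D_\omega|^{s-\beta}v_\omega\|_2\,d\omega .
\]
Plancherel's theorem shows that
\begin{align*}
\fint\||D_\omega|^{s+\beta}u\|_2^2\,d\omega&=m(s+\beta)Z^2,\\
\fint\||D_\omega|^{s-\beta}v_\omega\|_2^2\,d\omega&=\Big(m(s-\beta)-\frac{m(s)^2}{m(s+\beta)}\Big)Z^2 .
\end{align*}
By the Cauchy--Schwarz inequality,
\[
\cE_{k'}\big(u,(-\Delta)^\beta u\big)\ge-C_0\an(k)\Big(\frac{m(s+\beta)m(s-\beta)}{m(s)^2}-1\Big)^{1/2}Z^2 .
\]
On $[0,\infty)$ we have $(\log m)''\le(\log\Gamma)''(\frac12)=\pi^2/2$. Since $\beta\le\frac12$, the expression in parentheses is at most $e^{\pi^2\beta^2/2}-1\le16\beta^2$.
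\end{proof}

\section{Maximal self-improvement}\label{sec:main}

Set $c_0=1/(8C_0)$. The two theorems of this section hold for elliptic coefficients $k$ and numbers $\beta$ with
\begin{equation}\label{eq:beta}
0<\beta\le\min\{s,1-s\},\qquad\beta\an(k)\le c_0\lambda .
\end{equation}
For a conductivity we have $\an(k)=0$, and then $s+\beta=\min\{1,2s\}$ is admissible.

\begin{theorem}[Maximal self-improvement]\label{thm:main}
There is $c_1=c_1(d)>0$ with the following property. Let $0<s_0\le s<1$, assume \eqref{eq:beta}, and let $2\le q\le2+c_1\lambda/\Lambda$. Let $u\in L^2(B_2)$ be a weak solution of $\cL_ku=f$ in $B_2$, with $f\in L^q(B_2)$. Then for every $\eta\in C_c^\infty(B_2)$,
\begin{equation}\label{eq:main}
\|\eta u\|_{H^{s+\beta,q}}\le C\big(\|u\|_{L^2(B_2)}+\Tail(u)+\lambda^{-1}\|f\|_{L^q(B_2)}\big),
\end{equation}
where $C=C(d,s_0,\Lambda/\lambda,\eta)$.
\end{theorem}

The assumptions are invariant under translations and dilations, so the theorem applies in any open set.

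\begin{remark}[Robustness as $s\nearrow1$]
If $s\ge\max\{\frac12,1-c_0\lambda/\Lambda\}$, then $\beta=1-s$ satisfies \eqref{eq:beta} for every elliptic $k$. So \eqref{eq:main} bounds $\|\nabla u\|_{L^q(B_1)}$, with $q>2$ and $C$ depending only on $d$ and $\Lambda/\lambda$.
\end{remark}

\begin{theorem}[Parabolic equations]\label{thm:parabolic}
Let $k(t,x,\omega)$ be measurable. Suppose that each $k(t)$ is an elliptic coefficient satisfying \eqref{eq:beta}, with the same $\lambda,\Lambda,\beta$. If $u_0\in H^\beta$ and $f\in L^2(0,T;H^{\beta-s})$, then the energy solution of $\partial_tu+\cL_{k(t)}u=f$, $u(0)=u_0$, satisfies
\[
u\in L^2(0,T;H^{s+\beta})\cap H^1(0,T;H^{\beta-s}).
\]
For $\beta=s\le\frac12$ this is maximal $L^2$-regularity.
\end{theorem}

We prepare the proofs with two lemmas. Given $k$ and $\beta$, consider the following statement.
\begin{itemize}
\item[$(R_p)$] For every $F\in H^{\beta-s,2}\cap H^{\beta-s,p}$, the unique solution $w\in H^s$ of $(\cL_k+\lambda)w=F$ in $\R^d$ satisfies $\lambda\|w\|_{H^{s+\beta,p}}\le C_p\|F\|_{H^{\beta-s,p}}$.
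\end{itemize}

\begin{lemma}\label{lem:global}
Under \eqref{eq:beta}, statement $(R_p)$ holds for $2\le p\le2+c_1(d)\lambda/\Lambda$, with $C_p=C(d)$.
\end{lemma}

\begin{proof}
Let $P=(1+|D|^{2\beta})J^{-s-\beta}$. By Mikhlin's theorem, $P$ is an isomorphism from $H^{\beta-s,p}$ onto $L^p$, with bounds that depend only on $d$ for $2\le p\le4$. By \eqref{eq:bounded}, the operator
\[
\mathcal T=P(\cL_k+\lambda)J^{-s-\beta}
\]
has norm at most $N=C(d)\Lambda$ on $L^2$ and on $L^4$. We may assume $N\ge\lambda$. For $g\in\cS$ and $u=J^{-s-\beta}g$, Proposition \ref{prop:coercive} gives
\begin{align}
\langle\mathcal Tg,g\rangle&=\big\langle(\cL_k+\lambda)u,(1+|D|^{2\beta})u\big\rangle\label{eq:garding}\\
&\ge\frac\lambda2\int(1+|\xi|^{2s})(1+|\xi|^{2\beta})|\cF u|^2\frac{d\xi}{(2\pi)^d}\ge\frac\lambda2\|g\|_2^2 .\notag
\end{align}
Put $\rho=\lambda/(2N)$ and $\tau=\rho/N$. Then $I-\tau\mathcal T$ has norm at most $(1-\rho^2)^{1/2}\le e^{-\rho^2/2}$ on $L^2$, and at most $1+\rho\le e^\rho$ on $L^4$. By the Riesz--Thorin theorem, its norm on $L^p$ is at most $e^{-\rho^2/4}$ for $2\le p\le2+\rho/8$.

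For these $p$, the series $g=\tau\sum_{n\ge0}(I-\tau\mathcal T)^nPF$ converges in $L^2\cap L^p$. It satisfies $\mathcal Tg=PF$ and $\|g\|_p\le C\tau\rho^{-2}\|PF\|_p=2C\lambda^{-1}\|PF\|_p$. The function $J^{-s-\beta}g$ lies in $H^s$ and solves the equation, so it equals $w$.
\end{proof}

\begin{lemma}[Localization]\label{lem:local}
Let $k$ be elliptic, $s\ge s_0$, $0<\beta\le\min\{s,1-s\}$ and $2\le q<\infty$. If $(R_p)$ holds for all $p\in[2,q]$, then \eqref{eq:main} holds. The constant depends only on $d,s_0,q,\Lambda/\lambda,\eta$ and the constants $C_p$.
\end{lemma}

\begin{proof}
We may assume $\lambda=1$. Let $Z$ be the sum in parentheses in \eqref{eq:main}. Choose $\tilde\eta\in C_c^\infty(B_2;[0,1])$ equal to $1$ near $\supp\eta$, and put $w=\tilde\eta u\in H^s$. For $\varphi\in\cS$ the equation gives $\cE_k(w,\eta\varphi)=\int(f+g)\eta\varphi$, where
\[
g(x)=c_{d,s}\int\frac{(1-\tilde\eta(y))u(y)}{|x-y|^{d+2s}}\,a_k(x,y)\,dy,\qquad|g|\le CZ\ \text{ on }\supp\eta .
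\]
We have the pointwise identity
\begin{equation}\label{eq:product}
\delta_h(\eta w)\,\delta_h\varphi-\delta_hw\,\delta_h(\eta\varphi)=w\,\delta_h\eta\,\delta_h\varphi-\varphi\,\delta_h\eta\,\delta_hw .
\end{equation}
Hence $\eta u=\eta w$ solves $(\cL_k+1)(\eta u)=F$ in $\R^d$, with
\[
\langle F,\varphi\rangle=\int(f+g+w)\eta\varphi\,dx+\frac1{m(s)}\int\!\!\fint k\,\big(w\,\cQ_{s,\omega}(\eta,\varphi)-\varphi\,\cQ_{s,\omega}(\eta,w)\big)\,d\omega\,dx .
\]
By density we may take $\varphi=\eta w$. The right-hand side of \eqref{eq:product} then equals $w(x)w(x+h)(\delta_h\eta)^2$. Since $\cQ_s(\eta,\eta)\le C$, this gives the Caccioppoli inequality $\|\eta u\|_{H^s}\le CZ$. It holds for every cutoff function, so also $\|w\|_{H^s}\le CZ$.

For $p,r\in[2,q]$, estimate \eqref{eq:leibniz-eta} with $t_2=s-\beta$ and a mollification of $w$ yield
\begin{equation}\label{eq:F}
|\langle F,\varphi\rangle|\le C\big(Z+\|w\|_p\big)\|\varphi\|_{H^{s-\beta,p'}}+C\|w\|_{H^{s-\beta,r}}\|\varphi\|_{r'} .
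\end{equation}
Taking $p=r=2$ and using $(R_2)$, we get $\|\eta u\|_{H^{s+\beta,2}}\le CZ$.

Now suppose that $\|\eta u\|_{H^{s+\beta,p_0}}\le C(\eta)Z$ for all cutoff functions and some $p_0\ge2$. Let $p_0\le p\le q$ with $\frac d{p_0}-\frac dp\le\frac{s_0}4$. Then $H^{s_0/2,p_0}\subset L^p$ and $H^{s_0/2,p'}\subset L^{p_0'}$. In particular, $\|w\|_p\le CZ$. If $2\beta\ge s_0/2$, then $\|w\|_{H^{s-\beta,p}}\le CZ$, and we take $r=p$ in \eqref{eq:F}. Otherwise $s-\beta\ge s_0/2$, and we take $r=p_0$. In both cases $\|F\|_{H^{\beta-s,p}}\le CZ$, and $(R_p)$ gives $\|\eta u\|_{H^{s+\beta,p}}\le CZ$. After a number of steps bounded in terms of $d$ and $s_0$, we reach $p=q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Lemmas \ref{lem:global} and \ref{lem:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parabolic}]
Let $V=H^{s+\beta}$, and equip $H=H^\beta$ with the scalar product $\langle u,(1+|D|^{2\beta})v\rangle$. With $H$ as pivot space, the dual of $V$ is $H^{\beta-s}$. The forms $\langle\cL_{k(t)}u,(1+|D|^{2\beta})v\rangle$ are measurable in $t$. They are uniformly bounded on $V$ by \eqref{eq:bounded}, and \eqref{eq:garding} is a uniform G\aa rding inequality for them. Lions' theorem \cite[Chapter 3]{LM72} gives a solution in $L^2(0,T;V)\cap H^1(0,T;V')$. It lies in the energy class $L^2(0,T;H^s)\cap H^1(0,T;H^{-s})$, where solutions are unique.
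\end{proof}

\begin{remark}
Let $s\le\frac12$ and $k=\sigma(x)$. By \eqref{eq:bounded} and $(R_2)$, the domain of $\cL_\sigma$ in $L^2$ is exactly $H^{2s}$. Proposition \ref{prop:coercive} gives $\lambda\|(-\Delta)^su\|_2\le\|\cL_\sigma u\|_2$ on this domain. Equality holds for $\sigma\equiv\lambda$.
\end{remark}

\section{Sharp higher integrability for matrix-valued coefficients}\label{sec:bmo}

In this section $k(x,\omega)=\langle\bbA(x)\omega,\omega\rangle$, where $\bbA$ is measurable and symmetric with eigenvalues in $[\lambda,\Lambda]$. We write $\cL_\bbA$ and $\cE_\bbA$, and use the spectral norm for matrices. Let $(g)_B$ be the mean of $g$ over a ball $B$, and set
\[
M^\sharp g(x)=\sup_{B\ni x}\fint_B|g-(g)_B|\,dy,\qquad[g]_{\rm BMO}=\|M^\sharp g\|_\infty .
\]

\begin{theorem}[Linear dependence on the exponent]\label{thm:bmo}
Let $s\in(\frac12,1)$. There is $c_2=c_2(d,s)>0$ such that the following holds for $q\in[2,\infty)$.
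\begin{enumerate}
\item[(a)] If $[\log\bbA]_{\rm BMO}\le c_2/q$, then \eqref{eq:main} holds with $\beta=1-s$ and $C=C(d,s,q,\Lambda/\lambda,\eta)$. In particular, $\nabla u\in L^q_{\rm loc}(B_2)$.
\item[(b)] If $t\in(0,1)$ and $[\log\bbA]_{\rm BMO}\le\frac{c_2}{3d}(1-t+\frac dq)$, then weak solutions of $\cL_\bbA u=0$ belong to $W^{t,q}_{\rm loc}$.
\end{enumerate}
\end{theorem}

\begin{remark}[Sharpness]
Let $d\ge2$. By \cite[Section 4]{BDKL25}, for every small $\delta>0$ the function $|x|^{-\delta}x_1$ solves such an equation in $B_1$ with $\|\log\bbA\|_\infty\le C(d,s)\delta$. Its gradient is not in $L^{d/\delta}_{\rm loc}$, and it is not in $W^{t,q}_{\rm loc}$ when $1-t+\frac dq=\delta$. Both thresholds in the theorem are thus optimal up to a constant factor.
\end{remark}

We start with a local version of \eqref{eq:bounded}.

\begin{lemma}\label{lem:piece}
Let $s>\frac12$, let $b$ be any coefficient, and let $u\in\cS$. Suppose that $v\in C_c^\infty(B_\rho)$ satisfies
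\begin{equation}\label{eq:normalized}
\||D|^{2s-1}v\|_6+\rho^{1-2s}\|v\|_6\le\rho^{-5d/6}.
\end{equation}
Then, for every $x\in B_\rho$,
\[
|\cE_b(u,v)|\le C(d,s)\,M_{3/2}(\nabla u)(x)\sum_{j\ge2}2^{-j(2s-1)}\Big(\fint_{B_{2^j\rho}}(b^*)^6\,dy\Big)^{1/6}.
\]
\end{lemma}

\begin{proof}
By scaling we may assume $\rho=1$. Let $\bar u=u-(u)_{B_3}$. Poincar\'e's inequality gives
\begin{equation}\label{eq:poincare}
\Big(\fint_{B_{2^j}}|\bar u|^{3/2}\,dy\Big)^{2/3}\le C2^jM_{3/2}(\nabla u)(x)\qquad(j\ge2).
\end{equation}
Let $\eta\in C_c^\infty(B_3)$ equal $1$ on $B_2$. By \eqref{eq:bounded} with $t_1=1$, $p_1=\frac32$ and $p_2=6$,
\[
|\cE_{b\one_{B_4}}(\eta\bar u,v)|\le C\|b^*\|_{L^6(B_4)}\|\nabla(\eta\bar u)\|_{3/2}\le C\|b^*\|_{L^6(B_4)}M_{3/2}(\nabla u)(x).
\]
The remaining parts contain no singularity:
\begin{align*}
|\cE_{b\one_{B_4^c}}(\eta\bar u,v)|&\le C\|\bar uv\|_1\int_{B_4^c}\frac{b^*(y)}{|y|^{d+2s}}\,dy,\\
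|\cE_b((1-\eta)\bar u,v)|&\le C\int_{B_1}\int_{B_2^c}\big(b^*(z)+b^*(y)\big)\frac{|v(z)||\bar u(y)|}{|y|^{d+2s}}\,dy\,dz .
\end{align*}
We split the integrals in $y$ into dyadic annuli and apply H\"older's inequality and \eqref{eq:poincare}. This gives the claim.
\end{proof}

\begin{lemma}\label{lem:sharp}
Let $s>\frac12$ and $\kappa=[\log\bbA]_{\rm BMO}\le c(d,s)$. For $u\in\cS$ put $G=J^{1-2s}(\cL_\bbA+\lambda)u$. Then
\[
M^\sharp(\nabla u)\le C(d,s)\,\kappa\,M_{3/2}(\nabla u)+C(d,s,\lambda,\Lambda)\,M_{3/2}G .
\]
\end{lemma}

\begin{proof}
Fix a ball $B\ni x$ with center $x_0$ and radius $R$. By duality it suffices to estimate $\int\nabla u\cdot\Phi$ for $\Phi\in C_c^\infty(B;\R^d)$ with $\int\Phi=0$ and $|\Phi|\le|B|^{-1}$.

Let $\bar\bbA=\exp((\log\bbA)_B)$ and $H=\log\bbA-\log\bar\bbA$. Duhamel's formula gives $|\bbA-\bar\bbA|\le|\bar\bbA||H|e^{|H|}$. For small $\kappa$, the John--Nirenberg inequality therefore yields
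\begin{equation}\label{eq:JN}
\Big(\fint_{2^nB}|\bbA-\bar\bbA|^6\,dy\Big)^{1/6}\le C|\bar\bbA|\,\kappa\,(1+n)e^{C\kappa n}\qquad(n\ge0).
\end{equation}
By \eqref{eq:polar}, the operator $\cL_{\bar\bbA}$ has the symbol
\[
\psi(\xi)=\frac{|\xi|^{2s}}{d+2s}\big(\tr\bar\bbA+2s\langle\bar\bbA\widehat\xi,\widehat\xi\rangle\big).
\]
Put $\varphi=(\cL_{\bar\bbA}+\lambda)^{-1}\dv\Phi\in H^\infty$. Then
\begin{equation}\label{eq:dual}
-\int\nabla u\cdot\Phi\,dy=\int G\,J^{2s-1}\varphi\,dy-\cE_{\bbA-\bar\bbA}(u,\varphi).
\end{equation}
The symbol of $\Phi\mapsto J^{2s-1}\varphi$ satisfies Mikhlin's condition of every order. Hence $\|J^{2s-1}\varphi\|_3\le C|B|^{-2/3}$, and $|J^{2s-1}\varphi(y)|\le CR|y-x_0|^{-d-1}$ outside $2B$; see \cite[Chapter VI]{Ste93}. So the first term on the right of \eqref{eq:dual} is bounded by $C(d,s,\lambda,\Lambda)M_{3/2}G(x)$.

For the second term we use
\begin{equation}\label{eq:symbol}
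\Big|\partial^\alpha\frac{\xi}{\psi(\xi)+\lambda}\Big|\le C(d,s,\alpha)\,|\bar\bbA|^{-1}|\xi|^{1-2s-|\alpha|}.
\end{equation}
This remains true when $\lambda$ is replaced by $\lambda R^{2s}$. So we may rescale and assume $B=B_1$. Since $0<2s-1<d$, the $j$-th derivatives of the kernel of the multiplier in \eqref{eq:symbol} are bounded by $C|\bar\bbA|^{-1}|y|^{2s-1-d-j}$. With Mikhlin's theorem and $\int\Phi=0$, we obtain
\begin{gather*}
\||D|^{2s-1}\varphi\|_6+\|\varphi\|_\infty\le C|\bar\bbA|^{-1},\\
|\varphi(y)|+|y||\nabla\varphi(y)|\le C|\bar\bbA|^{-1}|y|^{2s-2-d}\qquad(|y|\ge2).
\end{gather*}
Using a dyadic partition of unity, write $\varphi=\sum_{l\ge2}\varphi_l$. Here $\varphi_2$ is supported in $B_4$, and $\varphi_l$ is supported in $B_{2^l}\setminus B_{2^{l-2}}$ for $l\ge3$. The sum converges in $H^1$. By the bounds above, $C^{-1}2^l|\bar\bbA|\varphi_l$ satisfies \eqref{eq:normalized} with $\rho=2^l$. For $l=2$ we use that cutoff functions act boundedly on $H^{2s-1,6}$, and for $l\ge3$ we interpolate between $\|\varphi_l\|_6$ and $\|\nabla\varphi_l\|_6$. Lemma \ref{lem:piece} and \eqref{eq:JN} now give
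\[
|\cE_{\bbA-\bar\bbA}(u,\varphi)|\le C\kappa\,M_{3/2}(\nabla u)(x)\sum_{l,j\ge2}2^{-l-j(2s-1)}(1+l+j)e^{C\kappa(l+j)},
\]
with $C=C(d,s)$. The series converges if $\kappa\le c(d,s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bmo}]
We may assume $\lambda=1$. Let $p\in[2,q]$. We use the Fefferman--Stein inequality in the form $\|g\|_p\le C(d)\,p\,\|M^\sharp g\|_p$ for $g\in L^p$, see \cite{BDGN22}. Moreover, $\|M_{3/2}g\|_p\le C(d)\|g\|_p$. If $c_2$ is small, the first term in Lemma \ref{lem:sharp} can be absorbed. So for $u\in\cS$ and $F=(\cL_\bbA+1)u$ we have $\|\nabla u\|_p\le C\|F\|_{H^{1-2s,p}}$. By \eqref{eq:bounded}, the function $u=F-\cL_\bbA u$ obeys the same bound in $H^{1-2s,p}$. Together these give
\[
\|u\|_{H^{1,p}}\le C\|(\cL_\bbA+1)u\|_{H^{1-2s,p}} .
\]
This estimate extends by density. It holds uniformly for the coefficients $\bbA^\tau$, $\tau\in[0,1]$, which depend continuously on $\tau$ in $L^\infty$. The operator
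\[
\cL_{\bbA^\tau}+1:\ H^{1,2}\cap H^{1,p}\to H^{1-2s,2}\cap H^{1-2s,p}
\]
is onto for $\tau=0$. By the method of continuity it is onto for $\tau=1$. Thus $(R_p)$ holds with $\beta=1-s$, and Lemma \ref{lem:local} proves (a).

For (b), apply (a) with the exponent $p=3d/(1-t+\frac dq)\ge2$. Since $1-\frac dp>t-\frac dq$ and $t<1$, we have $W^{1,p}_{\rm loc}\subset W^{t,q}_{\rm loc}$.
\end{proof}

\section{Counterexamples}\label{sec:examples}

For an elliptic $k$ and $g\in C_c^\infty(\R^d\setminus\overline{B_2})$, let $u[k,g]\in H^s$ be the unique weak solution of $\cL_ku=0$ in $B_1$ with $u=g$ outside $B_1$. We will use the following observation twice:
\begin{equation}\label{eq:nontrivial}
s\ge\tfrac12,\quad0\le g\not\equiv0\qquad\Longrightarrow\qquad\partial_1u[k,g]\not\equiv0\ \text{ in }B_1 .
\end{equation}
Otherwise, on almost every line parallel to $e_1$, the function $u-g$ is a multiple of the indicator of an interval and belongs to $H^{1/2}(\R)$. This forces $u=g$, which is impossible because $\cL_kg<0$ in $B_1$.

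\subsection{The order of differentiability}

\begin{theorem}[Optimality]\label{thm:optimal}
Let $d\ge1$, $s\in(0,1)$, $\theta=\min\{1,2s\}$ and $\kappa\in(0,\frac12]$. Let
\[
\sigma(x)=1+\kappa\sum_{j\ge1}j^{-2}\cos(2^jx_1).
\]
There is a weak solution $u\in H^s$ of $\cL_\sigma u=0$ in $B_1$ such that $u\notin H^{t,p}_{\rm loc}(B_1)$ for all $t>\theta$ and $p>1$.
\end{theorem}

\begin{proof}
\textbf{Step 1: Oscillating test functions.} Fix $p\in(1,2]$ and $\eta\in C_c^\infty(B_1)$. For $N=2^j$ and $w\in\cS$, put
\begin{gather*}
\varphi_j=\eta e^{iNx_1},\qquad\Psi=\eta\big((-\Delta)^sw+2siN^{2s-1}\partial_1w\big),\\
\ell_j(w)=N^{\theta-2s}\Big(\cE_\sigma(w,\varphi_j)-\frac\kappa{4j^2}\int\Psi\,dx\Big).
\end{gather*}
Note that $N^{2s-\theta}=\max\{1,N^{2s-1}\}$. By \eqref{eq:bounded} we have $|\ell_j(w)|\le C\|w\|_{H^{\theta,p}}$.

Let $R_N$ have the symbol $|Ne_1+\xi|^{2s}-N^{2s}-2sN^{2s-1}\xi_1$, whose modulus is at most $CN^{2s-2}|\xi|^2$. By \eqref{eq:three},
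\[
2\cQ_s(w,\varphi_j)=e^{iNx_1}\big(\Psi+wR_N\eta-R_N(w\eta)\big).
\]
We integrate this against $\sigma$, whose Fourier coefficients are summable. The Fourier transforms of the last two terms are bounded by $CN^{2s-2}\|w\|_{H^{3,p}}$. In the first term, the frequency $-Ne_1$ of $\sigma$ contributes $\frac\kappa{2j^2}\int\Psi$, and the other frequencies contribute at most $CN^{-1}\|\nabla\Psi\|_1$. Hence $|\ell_j(w)|\le CN^{-1}\|w\|_{H^{3,p}}$. By interpolation,
\begin{equation}\label{eq:ell}
|\ell_j(w)|\le CN^{-\frac{t-\theta}{3-\theta}}\|w\|_{H^{t,p}}\qquad(\theta<t<3).
\end{equation}

\textbf{Step 2: Rigidity of more regular solutions.} Let $u\in H^s\cap H^{t,p}_{\rm loc}(B_1)$ be a solution, with $t>\theta$. We may assume $t<3$ and $p\le2$. Let $\tilde\eta\in C_c^\infty(B_1)$ equal $1$ near $\supp\eta$, and put $w=\tilde\eta u$. The functions $g_1=(-\Delta)^s(w-u)$ and $g_2=(-\Delta)^s(\sigma(w-u))$ are smooth near $\supp\eta$. The equation gives
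\[
\cE_\sigma(w,\varphi_j)=\frac12\int(\sigma g_1+g_2)\varphi_j\,dx=\frac\kappa{4j^2}\int\eta g_1\,dx+O(N^{-1}).
\]
By \eqref{eq:ell}, $j^2\ell_j(w)\to0$. This means that
\[
N^{\theta-2s}\langle(-\Delta)^su,\eta\rangle+2siN^{\theta-1}\langle\partial_1u,\eta\rangle\to0 .
\]
Thus $\partial_1u=0$ in $B_1$ if $s\ge\frac12$, and $(-\Delta)^su=0$ in $B_1$ if $s<\frac12$.

\textbf{Step 3: Choice of the solution.} If $s\ge\frac12$, the theorem follows from \eqref{eq:nontrivial}. Let $s<\frac12$. Choose $\chi\in C_c^\infty(B_1)$ with $\int\chi=0$ and $\int\sigma\chi\ne0$, and put $g_n=(2\pi n)^{d+2s}\chi(\cdot-2\pi ne_1)$. Since $\sigma$ is periodic, $(-\Delta)^sg_n\to0$ and $\cL_\sigma g_n\to c\ne0$ uniformly in $B_1$. Suppose that all $u_n=u[\sigma,g_n]$ satisfy $(-\Delta)^su_n=0$ in $B_1$. Then $u_n-g_n\to0$ in $H^s$. This contradicts $\cL_\sigma(u_n-g_n)\to-c$ in $B_1$. So one of the functions $u_n$ has the required property.
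\end{proof}

\subsection{Strong anisotropy}
The next example uses iterated laminates. For their use in the local regularity theory, see \cite{Far03}.

\begin{theorem}[Failure for strong anisotropy]\label{thm:aniso}
Let $d\ge2$ and $s\in(\frac12,1)$. There are an elliptic coefficient $k$ and a weak solution $u\in H^s$ of $\cL_ku=0$ in $B_1$ with $u\notin W^{1,2}_{\rm loc}(B_1)$.
\end{theorem}

\begin{proof}
Let $\gamma\in(0,\frac1{10})$ be a small number and $\epsilon=\gamma^{2s}$. Consider the two spherical caps of radius $\gamma/2$ centered at $\pm(\sqrt{1-\gamma^2}\,e_1+\gamma e_2)$. Let $k_1(\omega)$ be the multiple of their indicator function with $\fint k_1=m(s)$. Define $k_2$ by exchanging the first two coordinates. The symbols of $\cL_{k_i}$ are $\psi_i(\xi)=m(s)^{-1}\fint k_i|\xi\cdot\omega|^{2s}d\omega$. They satisfy $\psi_2(e_2)\le1$ and
\begin{equation}\label{eq:psi}
\psi_1(e_2)+|\partial_2\psi_1(e_2)|\le C\epsilon,\qquad\partial_1\psi_1(e_2)\ge\frac{c\,\epsilon}\gamma,\qquad\partial_j\psi_1(e_2)=0\quad(j\ge3),
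\end{equation}
with absolute constants $c,C>0$. We use coefficients
\[
k(x,\omega)=\epsilon+\sigma_1(x)k_1(\omega)+\sigma_2(x)k_2(\omega),\qquad0\le\sigma_i\le4 .
\]
We say that $k$ has \emph{type $1$} on an open set $E\subset B_1$ if $(\sigma_1,\sigma_2)=(2,\epsilon)$ there, and \emph{type $2$} if $(\sigma_1,\sigma_2)=(\epsilon,2)$. Fix $g$ as in \eqref{eq:nontrivial} and write $u[k]=u[k,g]$. Norms of distributional derivatives may be infinite below.

If $\sigma_i^N\to\sigma_i$ weakly-$*$ in $L^\infty$, then $u[k^N]\to u[k]$ in $L^2$. Indeed, the solutions are bounded in $H^s$ and precompact in $L^2$. In the weak formulation, the region $|x-y|<r$ contributes $O(r^{1-s})$ uniformly in $N$, and the remaining part passes to the limit. Uniqueness identifies the limit.

\textbf{Step 1: Amplification.} Let $k$ have type $1$ on $E$, and let $k^N=k+\one_E\cos(Nx_2)k_1$. Put $u=u[k]$ and $u^N=u[k^N]$, so that $u^N\to u$ in $L^2$. We claim that
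\begin{equation}\label{eq:amplify}
\|\partial_1u\|_{L^2(E)}\le C\gamma Z,\qquad Z=\liminf_{N\to\infty}\|\partial_2u^N\|_{L^2(E)},
\end{equation}
with $C$ independent of $\gamma$. We may assume $Z<\infty$ and pass to a subsequence that realizes the lower limit.

Take $\eta\in C_c^\infty(E)$ and $\varphi=N^{1-2s}\eta e^{iNx_2}$. Let $\tilde k^N=\epsilon+(2+\cos Nx_2)k_1+\epsilon k_2$. The kernels of $k^N$ and $\tilde k^N$ agree on $E\times E$, and $\|\varphi\|_2\to0$. So the equation for $u^N$ implies $\int u^N\cL_{\tilde k^N}\varphi\to0$. To compute $\cL_{\tilde k^N}\varphi$, we apply
\[
2\cL_{\sigma k_1}\varphi=\sigma\cL_{k_1}\varphi+\cL_{k_1}(\sigma\varphi)-\varphi\cL_{k_1}\sigma
\]
with $\sigma=e^{\pm iNx_2}$. We expand the symbols by means of
\[
|\psi(\xi+\zeta)-\psi(\xi)-\nabla\psi(\xi)\cdot\zeta|\le C|\zeta|^{2s},
\]
which holds for $\psi_1$, $\psi_2$ and $|\cdot|^{2s}$. The result is
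\[
\cL_{\tilde k^N}\varphi=N\eta\big(\alpha_1e^{iNx_2}+\alpha_2e^{2iNx_2}\big)-\tfrac i4\nabla\psi_1(e_2)\cdot\nabla\eta+r_N .
\]
Here $r_N\rightharpoonup0$ in $L^2$, and the numbers $\alpha_1=\epsilon+2\psi_1(e_2)+\epsilon\psi_2(e_2)$ and $\alpha_2=4^{s-1}\psi_1(e_2)$ are at most $C\epsilon$. We multiply by $u^N$ and integrate the first term by parts in $x_2$. In the limit we get
\[
\Big|\int u\,\nabla\psi_1(e_2)\cdot\nabla\eta\,dx\Big|\le C\epsilon Z\|\eta\|_2 .
\]
We also have $|\int u\,\partial_2\eta|\le Z\|\eta\|_2$. With \eqref{eq:psi}, this proves \eqref{eq:amplify}.

\textbf{Step 2: Change of type.} Let $k'$ be one of the coefficients $k^N$. On $E$ it has $1\le\sigma_1\le3$ and $\sigma_2=\epsilon$. Put $E^L=\{x\in E:Lx_1\in(0,\frac\epsilon2)+\mathbb Z\}$. Define $\hat k^L$ by keeping $k'$ outside $E$ and replacing $(\sigma_1,\sigma_2)$ with
\[
(\epsilon,2)\ \text{ on }E^L,\qquad\Big(\frac{\sigma_1-\epsilon^2/2}{1-\epsilon/2},\,0\Big)\ \text{ on }E\setminus E^L .
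\]
Then $\hat k^L$ has type $2$ on $E^L$. It converges weakly-$*$ to $k'$ as $L\to\infty$, so $u[\hat k^L]\to u[k']$ in $L^2$. For $\eta\in C_c^\infty(E)$, test $\partial_2u[\hat k^L]$ with $\eta\one_{E^L}$. The slabs are invariant in the direction $e_2$, so the derivative falls on $\eta$ only. Since $\one_{E^L}\rightharpoonup\frac\epsilon2\one_E$, we obtain
\begin{equation}\label{eq:transfer}
\liminf_{L\to\infty}\|\partial_2u[\hat k^L]\|_{L^2(E^L)}\ge\sqrt{\epsilon/2}\;\|\partial_2u[k']\|_{L^2(E)} .
\end{equation}

\textbf{Step 3: Iteration.} Together, \eqref{eq:amplify} and \eqref{eq:transfer} gain a factor $c\gamma^{s-1}$. Fix $\gamma$ so that this factor exceeds $2$. Both steps also apply with the indices $1$ and $2$ exchanged.

Let $k^{(0)}$ be independent of $x$ and of type $1$. By \eqref{eq:nontrivial} there are a ball $E_0\Subset B_1$ and $\mu>0$ with $\|\partial_1u[k^{(0)}]\|_{L^2(E_0)}>\mu$. By induction we obtain open sets $E_n$ and coefficients $k^{(n)}$ of alternating type $i_n$ on $E_n$, such that
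\begin{gather*}
E_{n+1}\subset E_n,\qquad|E_{n+1}|\le\tfrac12|E_n|,\qquad k^{(n+1)}=k^{(n)}\ \text{ outside }E_n,\\
\|\partial_{i_n}u[k^{(n)}]\|_{L^2(E_n)}>2^n\mu .
\end{gather*}
At each stage, $u[k^{(n+1)}]$ can be taken arbitrarily close to $u[k^{(n)}]$ in $L^2$. The sets $U_n=\{v\in L^2:\|\nabla v\|_{L^2(E_0)}>2^n\mu\}$ are open in $L^2$, by lower semicontinuity. So we can arrange, for each $n$, that all later solutions stay in a closed ball contained in $U_n$. The coefficients $k^{(n)}$ converge almost everywhere to an elliptic coefficient $k$. Then $u[k]=\lim u[k^{(n)}]$ belongs to every $U_n$, and $\nabla u[k]\notin L^2(E_0)$.
\end{proof}

\begin{remark}[General coefficients $a(x,y)$]\label{rem:twopoint}
Without the structure \eqref{eq:ak}, the gain can be arbitrarily small, even for $d=1$. Let $s=\frac12$ and $\alpha\in(0,\frac12)$. Let $a(x,y)=\Lambda$ if $x_1y_1>0$ and $a(x,y)=1$ otherwise, where
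\[
\Lambda\int_1^\infty\frac{y^\alpha+y^{-\alpha}-2}{(y-1)^2}\,dy=\int_0^\infty\frac{1+y^\alpha}{(1+y)^2}\,dy .
\]
This identity says that $u=\operatorname{sgn}(x_1)|x_1|^\alpha$ satisfies \eqref{eq:intro} at $x_1=1$. By symmetry and scaling it does so for all $x_1\ne0$. Test functions that vanish near $\{x_1=0\}$ are dense in $H^{1/2}$, so $u$ is a weak solution in $\R^d$. It does not belong to $H^{1/2+\alpha}_{\rm loc}$.
\end{remark}

\appendix

\section{Fractional Leibniz rule with uniform constants}\label{app}

We prove Lemma \ref{lem:leibniz} by the usual paraproduct decomposition, keeping track of the constants. By Fubini's theorem and H\"older's inequality we may assume $d=1$. We treat \eqref{eq:leibniz-eta} as the case $p_1=\infty$, $r=p_2$ of \eqref{eq:leibniz}, in which $\||D|^{t_1}u\|_{p_1}$ is replaced by $\|\cF(|D|^{t_1}u)\|_1$. This quantity is at most $C\|u\|_{H^2(\R)}$, so it is bounded uniformly over all restrictions of $\eta$ to lines.

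Let $\chi\in C_c^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$. Let $S_j$ have the symbol $\chi(2^{-j}\xi)$, and put $\Delta_j=S_j-S_{j-1}$. We use four facts, whose constants depend at most on the integrability exponents.

\begin{enumerate}
\item[(A)] For $0\le\gamma<2$ we have $||D|^\gamma S_jf|\le C2^{j\gamma}Mf$. Indeed, the singular integral formula for $|D|^\gamma$ has a constant at most $C\gamma(2-\gamma)$. Splitting that integral at distance $1$ gives
\[
\big||D|^\gamma\cF^{-1}\chi(x)\big|\le C\gamma(1+|x|)^{-1-\gamma}+C(1+|x|)^{-2}.
\]
This majorant decreases in $|x|$ and has uniformly bounded integral.
\item[(B)] If $\cF f$ is supported in $\{|\xi|\le2^{j+2}\}$, then $|f(x-h)|\le C(1+2^j|h|)^2Mf(x)$. This follows from $f=S_{j+2}f$.
\item[(C)] If $\cF F_j$ is supported in $\{2^{j-2}\le|\xi|\le2^{j+2}\}$, then finite sums satisfy $\|\sum F_j\|_r\le C\|(\sum|F_j|^2)^{1/2}\|_r$ for $1\le r<\infty$. For $r=1$ this is a consequence of the Littlewood--Paley characterization of the Hardy space; see \cite[Sections 2.2 and 7.5]{Gra14}.
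\item[(D)] For $t\in[0,1]$, the function $W_tv=(\sum_j(2^{jt}M\Delta_jv)^2)^{1/2}$ satisfies $\|W_tv\|_p\le C\||D|^tv\|_p$. This follows from the Littlewood--Paley inequality and the vector-valued maximal inequality. With the above convention it is immediate for $p=\infty$.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:leibniz}]
By Fatou's lemma we may replace $u$ and $v$ by $(S_n-S_{-n})u$ and $(S_n-S_{-n})v$, so that all sums are finite. Then
\[
\cQ_s(u,v)=\sum_j\cQ_s(S_{j-3}u,\Delta_jv)+\sum_j\cQ_s(\Delta_ju,S_{j-3}v)+\sum_{|i-j|\le2}\cQ_s(\Delta_iu,\Delta_jv).
\]

Consider the first sum. Put $f=|D|^{t_1}u$, $U=S_{j-3}u$ and $V=\Delta_jv$. The Fourier transforms of $V$, $UV$ and $\cQ_s(U,V)$ are supported in the annulus of (C). There $|D|^{2s}$ acts by convolution with $K_j(h)=2^{j(1+2s)}K(2^jh)$, where $K$ is bounded in $\cS$ uniformly in $s$. By \eqref{eq:three},
\[
2\cQ_s(U,V)(x)=V(x)|D|^{2s}U(x)+\int K_j(h)\big(U(x)-U(x-h)\big)V(x-h)\,dh .
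\]
Let $\mathcal H$ be the Hilbert transform. By (A) we have $||D|^{2s}U|\le C2^{jt_2}Mf$ and $|U'|\le C2^{j(1-t_1)}M\mathcal Hf$. By (B), the integral is bounded by $C2^{j(2s-1)}M(U')\,MV$. Hence
\[
|\cQ_s(U,V)|\le C\,(Mf+MM\mathcal Hf)\,2^{jt_2}M\Delta_jv .
\]
By (C), (D) and H\"older's inequality, the first sum has the required bound. The second sum is treated in the same way, with the roles of $u$ and $v$ exchanged.

In the third sum, let $U=\Delta_iu$ and $V=\Delta_jv$. The operator $S_{j+4}$ leaves $U$, $V$ and $UV$ unchanged. For $\phi\in L^{r'}$, formula \eqref{eq:three} and (A) therefore give
\[
\Big|\int\phi\,\cQ_s(U,V)\,dx\Big|\le C2^{2sj}\int M\phi\,MU\,MV\,dx .
\]
The sum over $|i-j|\le2$ is at most $C\int M\phi\,W_{t_1}u\,W_{t_2}v\,dx$. Since $r'>1$, we conclude with (D) and H\"older's inequality.
\end{proof}

\begin{thebibliography}{BDGN22}
\small

\bibitem[ABES19]{ABES19} P.~Auscher, S.~Bortz, M.~Egert and O.~Saari, \emph{Nonlocal self-improving properties: a functional analytic approach}, Tunis. J. Math. 1 (2019), 151--183.

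\bibitem[BDGN22]{BDGN22} A.~Kh.~Balci, L.~Diening, R.~Giova and A.~Passarelli di Napoli, \emph{Elliptic equations with degenerate weights}, SIAM J. Math. Anal. 54 (2022), 2373--2412.

\bibitem[BDKL25]{BDKL25} A.~Kh.~Balci, L.~Diening, M.~Kassmann and H.-S.~Lee, \emph{Nonlocal Meyers' example}, arXiv:2505.07786.

\bibitem[BR13]{BR13} R.~F.~Bass and H.~Ren, \emph{Meyers inequality and strong stability for stable-like operators}, J. Funct. Anal. 265 (2013), 28--48.

\bibitem[CC03]{CC03} A.~C\'ordoba and D.~C\'ordoba, \emph{A pointwise estimate for fractionary derivatives with applications to partial differential equations}, Proc. Natl. Acad. Sci. USA 100 (2003), 15316--15317.

\bibitem[Far03]{Far03} D.~Faraco, \emph{Milton's conjecture on the regularity of solutions to isotropic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003), 889--909.

\bibitem[FMSY22]{FMSY22} M.~M.~Fall, T.~Mengesha, A.~Schikorra and S.~Yeepo, \emph{Calder\'on--Zygmund theory for non-convolution type nonlocal equations with continuous coefficient}, Partial Differ. Equ. Appl. 3 (2022); arXiv:2109.04879.

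\bibitem[Gra14]{Gra14} L.~Grafakos, \emph{Modern Fourier analysis}, third edition, Springer, 2014.

\bibitem[HV03]{HV03} C.~Houdr\'e and J.~Villa, \emph{An example of infinite dimensional quasi-helix}, Contemp. Math. 336 (2003), 195--201.

\bibitem[JK81]{JK81} D.~S.~Jerison and C.~E.~Kenig, \emph{The Dirichlet problem in non-smooth domains}, Ann. of Math. 113 (1981), 367--382.

\bibitem[KMS15]{KMS15} T.~Kuusi, G.~Mingione and Y.~Sire, \emph{Nonlocal self-improving properties}, Anal. PDE 8 (2015), 57--114.

\bibitem[KNS22]{KNS22} T.~Kuusi, S.~Nowak and Y.~Sire, \emph{Gradient regularity and first-order potential estimates for a class of nonlocal equations}, arXiv:2212.01950.

\bibitem[KPV93]{KPV93} C.~E.~Kenig, G.~Ponce and L.~Vega, \emph{Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle}, Comm. Pure Appl. Math. 46 (1993), 527--620.

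\bibitem[Li19]{Li19} D.~Li, \emph{On Kato--Ponce and fractional Leibniz}, Rev. Mat. Iberoam. 35 (2019), 23--100.

\bibitem[LM72]{LM72} J.-L.~Lions and E.~Magenes, \emph{Non-homogeneous boundary value problems and applications I}, Springer, 1972.

\bibitem[LN09]{LN09} P.~Lei and D.~Nualart, \emph{A decomposition of the bifractional Brownian motion and some applications}, Statist. Probab. Lett. 79 (2009), 619--624.

\bibitem[LS26]{LS26} H.-S.~Lee and K.~Song, \emph{Self-improving properties for the fractional $p$-Laplacian via nonlinear commutators}, arXiv:2606.26610.

\bibitem[LWZ26]{LWZ26} Z.~Li, L.~Wang and C.~Zhou, \emph{$H^{s,p}$ estimates for weak solutions of fractional nonlocal equations in divergence form}, arXiv:2611.07606.

\bibitem[Mey63]{Mey63} N.~G.~Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 189--206.

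\bibitem[MS26]{MS26} T.~Mengesha and A.~J.~Salgado, \emph{Self-improving properties for a class of elliptic and parabolic equations on bounded domains}, arXiv:2606.06677.

\bibitem[MSY21]{MSY21} T.~Mengesha, A.~Schikorra and S.~Yeepo, \emph{Calder\'on--Zygmund type estimates for nonlocal PDE with H\"older continuous kernel}, Adv. Math. 383 (2021); arXiv:2001.11944.

\bibitem[Now23]{Now23} S.~Nowak, \emph{Improved Sobolev regularity for linear nonlocal equations with VMO coefficients}, Math. Ann. 385 (2023); arXiv:2108.02856.

\bibitem[Sch16]{Sch16} A.~Schikorra, \emph{Nonlinear commutators for the fractional $p$-Laplacian and applications}, Math. Ann. 366 (2016), 695--720.

\bibitem[Ste93]{Ste93} E.~M.~Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem[SWZ20]{SWZ20} A.~Spener, F.~Weber and R.~Zacher, \emph{The fractional Laplacian has infinite dimension}, Comm. Partial Differential Equations 45 (2020), 57--75.

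\end{thebibliography}

\end{document}
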